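\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\title[Compact generation of D-modules and limits of arcs]{Compact generation of D-modules on algebraic stacks and limits of arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Example}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Log}{\mathsf{Log}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\dR}{\Gamma_{\mathrm{dR}}}
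\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
Let $Y$ be an algebraic stack with affine stabilizers, locally of finite type over an algebraically closed field of characteristic zero and not necessarily quasi-compact. We give a necessary and sufficient condition for the derived category of D-modules on $Y$ to be compactly generated, which solves a problem raised by Drinfeld and Gaitsgory. To a punctured curve in $Y$ we attach a set of limit points, defined by nearby cycles. The condition is that the limit points of the curves lying in a quasi-compact open substack remain in a quasi-compact open substack. We also prove that the category is compactly generated as soon as it is dualizable, and we characterize the co-truncative open substacks in the same terms. For a Deligne--Mumford stack the condition says that the irreducible components are quasi-compact.
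\end{abstract}

\maketitle

\section*{Introduction}

Much of what can be done with a large triangulated category depends on its having enough compact objects. For quasi-coherent sheaves on a quasi-compact and quasi-separated scheme these are provided by the work of Thomason, Neeman, Bondal and Van den Bergh, see \cite{Ne} and \cite{BV}. One starts with generators on an open subset and shows that they extend, up to direct summands, to compact objects on the whole scheme. For D-modules on a quasi-compact stack with affine stabilizers, compact generation is a theorem of Drinfeld and Gaitsgory \cite{DG1}.

Many moduli stacks, however, are not quasi-compact. On such a stack $Y$ a compact D-module has to be the $!$-extension of its restriction to a quasi-compact open substack. The difficulty is that $!$-extension is \emph{a priori} defined only on holonomic modules, and these do not generate the category $\D(Y)$ of all D-modules. In \cite{DG2}, Drinfeld and Gaitsgory call an open substack \emph{co-truncative} if $!$-extension from it is always defined, and they call $Y$ \emph{truncatable} if it is covered by quasi-compact co-truncative open substacks. This property implies that $\D(Y)$ is compactly generated, and they establish it for the stack of $G$-bundles on a curve, $G$ reductive. In the opposite direction, they show that compact generation fails for a smooth scheme containing a divisor that is not quasi-compact. Further moduli stacks have been studied since then: there is a positive result for Iwahori level structures \cite{Na} and a negative one for principal level structures \cite{Lev}. Drinfeld and Gaitsgory observe in \cite[\S 0.1]{DG2} that compact generation must reflect some geometric property of $Y$, and they leave open the problem of finding a necessary and sufficient condition.

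In this paper we give such a condition. Let $C$ be a smooth curve with a point $0$, and let $\sigma \colon C \setminus \{0\} \to Y$ be a map. We define a set $\Lim(\sigma)$ of points of $Y$. If $Y$ is a scheme, it is the set of limits of $\sigma(t)$ as $t \to 0$. If $Y$ is a quotient stack over the complex numbers, a point $y$ belongs to it when the parts of the orbits $\sigma(t)$, $|t| = \delta$, that lie in a small closed ball around $y$ carry some compactly supported cohomology. We say that $Y$ has \emph{bounded limits} if for each quasi-compact open substack $U$ the sets $\Lim(\sigma)$, for all $\sigma$ with values in $U$, lie in one quasi-compact open substack. Our main result, Corollary \ref{main}, says that $\D(Y)$ is compactly generated if and only if it is dualizable, if and only if $Y$ has bounded limits. Moreover, $U$ is co-truncative exactly when it contains all these limit sets. Thus both properties, although they concern non-holonomic modules, are of a topological nature.

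To pass from one kind of module to the other, we write a generator as the integral of a family of holonomic modules over a parameter variety. We extend this family coherently to a compactification of the parameter variety, and the limit sets tell us where the fibres of the extension live. The extensions that we use are a relative form of Deligne's canonical extension \cite{De}. They are close to the $V$-filtration of Kashiwara and Malgrange \cite{Ka}, to Sabbah's version of it in several variables \cite{Sa}, and to Steenbrink's description of nearby cycles \cite{St}. We prove the properties that we need directly from semistable reduction \cite{AK}, \cite{ALT}.

The paper is organized as follows. The first section collects the facts about D-modules and dualizable categories that we quote. The second one defines limit sets and gives their topological meaning. In the third section we construct the extensions just mentioned, which we call lattices. The fourth section uses them to produce compact generators. In the fifth section we show that dualizability forces the limits to be bounded, and we obtain the main result. The last section contains some consequences, among them the case of Deligne--Mumford stacks.

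\section{Compact, coherent and safe objects}

In this section we fix the notation and state the known results that will be used later.

\begin{para}\label{conv}
\textbf{Conventions}.
The field $k$ is algebraically closed of characteristic zero. Schemes are of finite type over $k$ unless otherwise stated, and varieties are integral and quasi-projective. As in \cite{DG2}, a \emph{stack} is an algebraic stack locally of finite type over $k$, with schematic quasi-compact diagonal and affine stabilizers. We fix a stack $Y$. The letters $U$, $V$, $W$ denote \emph{quasi-compact} open substacks of $Y$. A \emph{chart} of $W$ is a smooth surjection from an affine scheme.

Categories are presentable, stable and $k$-linear, functors are derived, and $\Hom$ is the complex of maps. A functor is \emph{continuous} if it preserves colimits. We use the same symbol for a continuous functor and for its tensor product with an identity functor. For a $k$-algebra $R$ we put $\C_R := \C \otimes \Mod_R$, the category of $R$-modules in $\C$.

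We have $\D(Y) = \lim_W \D(W)$, and $\D(W)$ satisfies descent along a chart. Restrictions and fibres of D-modules are taken with $f^!$, and their tensor product is the $!$-tensor product. For a schematic quasi-compact map $f$, the de Rham direct image $f_*$ is continuous and satisfies base change and the projection formula. An object $E$ is \emph{extended from} $V$ if $E \cong j_*j^*E$, where $j$ is the inclusion of $V$. On a smooth variety $T$ we work with left $\CD_T$-modules, normalized so that $f^!$ is the inverse image of $\CO$-modules. We write $\Gamma(T,-)$ for the cohomology of the underlying $\CO_T$-module and $\dR$ for de Rham cohomology.
\end{para}

\begin{para}\label{facts}
An object of $\D(W)$ is \emph{coherent} if its restriction to a chart is compact. An object $B$ is \emph{safe} if $\dR(W, B \otimes -)$ is continuous. The following is proved in \cite[\S\S 7.3, 8, 9.1, 9.2]{DG1}.
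\begin{enumerate}
\item $\D(W)$ is compactly generated, and $\D(W) \otimes \D(T) \cong \D(W \times T)$ for every scheme $T$.
\item Verdier duality $\DD$ acts on coherent objects, and for $F$ coherent and $N$ arbitrary, $\Hom(\DD F, N) \cong \dR(W, F \otimes N)$.
\item An object is compact if and only if it is coherent and safe. The functor $\DD$ preserves compact objects.
\item There is a pairing $\langle -,- \rangle$, continuous in each variable, that identifies $\D(W)$ with its dual. It comes with a natural map $\langle B, N\rangle \to \dR(W, B \otimes N)$, which is an isomorphism if $B$ or $N$ is safe.
\end{enumerate}
On a scheme every object is safe. By the projection formula, safety is preserved by tensoring with any object, and by $f_*$ and $f^!$ for $f$ schematic. If $T$ is a smooth variety, (4) gives an object $P_T \in \D(T)$ with $\Gamma(T,-) = \dR(T, P_T \otimes -)$. Hence $\Gamma(T,-) \colon \D(W \times T) \to \D(W)$ preserves safety too. Finally, for $F$ coherent, descent shows that $\Hom(F,-)$ commutes with filtered colimits that are uniformly bounded below.
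\end{para}

\begin{para}\label{dual}
\textbf{Dualizable categories}.
A compactly generated category is dualizable. A morphism $\varphi \colon M \to M'$ is called \emph{compact} if, for every map $u$ from $M'$ to a filtered colimit, $u\varphi$ factors through one of the terms. A dualizable category $\C$ has the following two properties, see \cite[\S D.7]{Lu} and \cite[\S 1]{Ef}.
\begin{enumerate}
\item It is the kernel of a localization $q \colon \mathsf{K} \to \mathsf{Q}$, where $\mathsf{K}$ and $\mathsf{Q}$ are compactly generated and $q$ preserves compact objects. The inclusion $\C \subset \mathsf{K}$ has a continuous right adjoint.
\item It is generated by the colimits of the sequences $M_0 \to M_1 \to \cdots$ of compact morphisms.
\end{enumerate}
\end{para}

\section{Limits of arcs}

In this section we introduce the condition that appears in the main result.

\begin{para}\label{kernel}
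Let $T$ be a smooth variety, $\sigma \colon T \to Y$ a map and $\gamma \colon T \to Y \times T$ its graph. We put
\[
K_\sigma := \gamma_* \CO_T \in \D(Y \times T).
\]
This object is holonomic. It is the family of the objects $\sigma(t)_*k$, and $f^!K_\sigma \cong K_{\sigma f}$ for every $f \colon T' \to T$. If $\sigma$ factors through $W$, then $\Gamma(T, K_\sigma) = \sigma_*P_T$ is safe on $W$, and the projection formula gives
\begin{equation}\label{pairing}
\langle \Gamma(T, K_\sigma), N \rangle \cong \Gamma(T, \sigma^!N), \qquad N \in \D(W),
\end{equation}
compatibly with the action of the functions on $T$.

Let $g \colon T \to \overline{T}$ be an open embedding. The holonomic object $g_!K_\sigma := \DD g_* \DD K_\sigma$ on $Y \times \overline{T}$ satisfies $\Hom(g_!K_\sigma, E) \cong \Hom(K_\sigma, g^*E)$ for every $E$, by \ref{facts}(2).
\end{para}

\begin{lem}\label{safe}
The restriction of $g_!K_\sigma$ to $W \times \overline{T}$ is compact for every $W$.
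\end{lem}

\begin{proof}
We apply \ref{facts}(3) repeatedly. Over $W$, the object $K_\sigma$ is safe and coherent, so it is compact, and so is $\DD K_\sigma$. Then $g_*\DD K_\sigma$ is safe and holonomic, so it is compact, and so is its dual.
\end{proof}

\begin{defn}
An \emph{arc} in $U$ is a map $\sigma \colon C \setminus \{0\} \to U$, where $C$ is a smooth curve and $0 \in C(k)$. Let $g \colon C \setminus \{0\} \to C$ be the inclusion. The \emph{limit set} of $\sigma$ in $Y$ is
\[
\Lim(\sigma) := \{\, y \in Y(k) \mid (y,0)^!\, g_!K_\sigma \neq 0 \,\}.
\]
It depends only on the germ of $\sigma$ at $0$. We say that $Y$ has \emph{bounded limits} if for every $U$ there is a $V \supset U$ such that $\Lim(\sigma) \subset V$ for all arcs $\sigma$ in $U$.
\end{defn}

\begin{rem}
Suppose that $k = \mathbb{C}$ and that the diagonal of $Y$ is separated. Choose a smooth map from an affine scheme $X \subset \mathbb{C}^n$ to $Y$ and a point $x \in X$ above $y$. Consider the natural map
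\[
h \colon X \times_Y (C \setminus \{0\}) \lto X \times (C \setminus \{0\}).
\]
By Verdier duality and the Riemann--Hilbert correspondence, $y \in \Lim(\sigma)$ if and only if the stalk of $g_*h_!\mathbb{C}$ at $(x,0)$ is not zero. Let $B_\varepsilon \subset X$ be the closed ball of radius $\varepsilon$ around $x$, and let $S_\delta$ be the circle of radius $\delta$ around $0$. For $0 < \delta \ll \varepsilon \ll 1$ the stalk is the cohomology of $h_!\mathbb{C}$ on the compact set $B_\varepsilon \times S_\delta$. Therefore
\[
y \in \Lim(\sigma) \iff H^*_c\bigl(h^{-1}(B_\varepsilon \times S_\delta), \mathbb{C}\bigr) \neq 0.
\]
This description is not needed for the proofs.
\end{rem}

\begin{ex}
Take $k = \mathbb{C}$ and $Y = [\mathbf{A}^2/\mathbf{G}_m]$, and let $U$ be the complement of the origin. If the weights are $(1,1)$, the origin is not a limit of any arc in $U$, because the space above is the product of a compact space with a half-open interval. If the weights are $(1,-1)$, the origin is a limit of $\sigma(t) = (t,1)$. Indeed, the orbits are now closed hyperbolas, so the space is compact and not empty.
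\end{ex}

\section{Logarithmic lattices}

The family $K_\sigma$ is in general not coherent relative to its parameter variety. In this section we show that, after a generically finite base change, it has a canonical relatively coherent extension to a compactification.

\begin{para}\label{log}
\textbf{Unipotent objects}.
A \emph{pair} is a smooth variety $T$ together with a strict normal crossings divisor $\Delta$. We put $T^\circ := T \setminus \Delta$ and denote by $g$ its inclusion in $T$. A map of pairs is a map $f \colon T' \to T$ with $f(T'^\circ) \subset T^\circ$. Let $\CD^{\log}_T \subset \CD_T$ be generated by $\CO_T$ and the vector fields tangent to $\Delta$, and let $\Log(T)$ be the derived category of quasi-coherent $\CD^{\log}_T$-modules. There are forgetful functors
\[
\D(T) \lto \Log(T) \lto \QCoh(T),
\]
compatible with inverse image along maps of pairs. The first one has the left adjoint $\ind := \CD_T \otimes_{\CD^{\log}_T} -$.

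Locally $T$ is affine, with \'etale coordinates $t_1, \dots, t_d$ such that $\Delta$ is given by $t_1 \cdots t_r = 0$. Put $A := \Gamma(T, \CD^{\log}_T)$ and $\theta_i := t_i \partial_{t_i}$ for $i \leq r$. Then $t_iA = At_i$, and the class of $\theta_i$ in $A/t_i$ is central and independent of the coordinates. For any category $\C$, an object $N \in \C \otimes \Log(T)$ is an $A$-module in $\C$. For $I \subset \{1, \dots, r\}$, let $\Delta_I$ be the locus where the $t_i$ with $i \in I$ vanish, and let $\Delta_I^\circ \subset \Delta_I$ be the open stratum. The restriction of $N$ to $\Delta_I$ is $N/t_I := (A/t_I) \otimes_A N$. It is a module over $k[\theta_I] := k[\theta_i \mid i \in I]$.

We say that an operator is \emph{locally nilpotent} on an object if inverting it gives zero. We call $N$ \emph{unipotent} if, locally on $T$, each $\theta_i$ is locally nilpotent on $N/t_i$. This property is stable under cones and colimits, and under continuous functors in the variable $\C$.
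\end{para}

\begin{lem}\label{unip}
Every object of $\C \otimes \D(T)$ is unipotent. The inverse image of a unipotent object by a map of pairs is unipotent.
\end{lem}

\begin{proof}
The first assertion holds because left multiplication by $\theta_i$ is zero on $\CD_T/t_i\CD_T$. For the second one, let $u = 0$ be a component of $\Delta'$, let $a_i$ be the order of $f^*t_i$ along it, and put $I := \{i \leq r \mid a_i > 0\}$. Then $(f^*N)/u$ is the inverse image of $N/t_I$. By the chain rule, $u\partial_u$ acts on it as $\sum_{i \in I} a_i\theta_i$, which is locally nilpotent.
\end{proof}

\begin{lem}\label{ff}
Let $L, N \in \C \otimes \Log(T)$ be unipotent, with $L$ compact. Then
\[
\Hom(L, N) \cong \Hom(L|_{T^\circ}, N|_{T^\circ}).
\]
In particular, $\Hom(\ind L, E) \cong \Hom(L|_{T^\circ}, g^*E)$ for all $E \in \C \otimes \D(T)$.
\end{lem}

\begin{proof}
The question is local on $T$. We have $N[t_1^{-1}] = \colim_n t_1^{-n}N$. For $n \geq 1$ the cone $Q_n$ of $t_1^{1-n}N \to t_1^{-n}N$ is the $A/t_1$-module $N/t_1$ with $\theta_1$ replaced by $\theta_1 - n$. So $\theta_1$ is invertible on $Q_n$, while it is locally nilpotent on $L/t_1$. Since $\theta_1$ is central in $A/t_1$, it follows that
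\[
\Hom_A(L, Q_n) = \Hom_{A/t_1}(L/t_1, Q_n) = 0.
\]
As $L$ is compact, we get $\Hom(L, N) \cong \Hom(L, N[t_1^{-1}])$. The object $N[t_1^{-1}]$ is again unipotent, and we repeat the argument with $t_2, \dots, t_r$. The last assertion follows from Lemma \ref{unip}.
\end{proof}

\begin{lem}\label{koszul}
Let $N \in \C \otimes \Log(T)$ be unipotent. In local coordinates,
\[
(\ind N)|_{\Delta_I^\circ} \cong (N|_{\Delta_I^\circ}) \otimes_{k[\theta_I]} k
\quad \text{in } \C \otimes \QCoh(\Delta_I^\circ).
\]
Consequently, the fibre of $N$ at a closed point of $T$ vanishes if and only if the fibre of $\ind N$ does, and $\ind N = 0$ implies $N = 0$.
\end{lem}

\begin{proof}
Removing the other components of $\Delta$, we may assume that $I = \{1, \dots, r\}$. The left side is $(\CD_T/\sum_{i \in I} t_i\CD_T) \otimes_A N$. Filter the first factor by the order in the $\partial_{t_i}$, $i \in I$. Since $\partial^\alpha\theta_i = (\theta_i + \alpha_i)\partial^\alpha$, the associated graded object is the direct sum, over $\alpha \in \mathbb{N}^I$, of the right $A$-modules $(A/t_I)/(\theta_i - \alpha_i)_{i \in I}$. Tensoring the summand of index $\alpha$ with $N$ gives the Koszul complex of the operators $\theta_i - \alpha_i$ on $N/t_I$. This complex is zero unless $\alpha = 0$, which proves the formula.

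The functor $- \otimes_{k[\theta_I]} k$ detects zero on the objects where the $\theta_i$ are locally nilpotent. Also, an object whose restrictions to all the strata vanish is zero. This gives the remaining assertions.
\end{proof}

\begin{para}\label{lattice}
\textbf{Lattices}.
Let $W$ be a quasi-compact stack, possibly a scheme. A \emph{lattice} on $W \times T$ is a unipotent object $L \in \D(W) \otimes \Log(T)$ whose image in $\D(X) \otimes \QCoh(T)$ is compact for a chart $X \to W$. This compactness means being bounded with coherent cohomology, so it is a smooth-local condition on $W$. If $L|_{T^\circ} \cong M$, we say that $L$ is a lattice \emph{of} $M \in \D(W \times T^\circ)$. Lattices are stable under cones and, by Lemma \ref{unip}, under inverse image by maps of pairs.

If $W$ is a scheme, a lattice is compact in $\D(W) \otimes \Log(T)$, because the logarithmic Spencer complex resolves it by finitely many objects induced from compact objects of $\D(W) \otimes \QCoh(T)$. Hence the conclusion of Lemma \ref{ff} holds for lattices on schemes, and then on stacks by descent. This has three consequences.
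\begin{enumerate}
\item Restriction to $T^\circ$ is fully faithful on lattices. In particular, a lattice of $M$ is unique.
\item If the restriction of $M$ to a chart has a lattice, then so does $M$. Indeed, by (1) on each term of the \v{C}ech nerve, the descent datum of $M$ lifts uniquely to the lattice.
\item If $L$ is a lattice of $K_\sigma$, then $\ind L \cong g_!K_\sigma$.
\end{enumerate}
\end{para}

\begin{para}\label{ssred}
\textbf{Semistable reduction}.
We will use the following theorem of Adiprasito, Liu and Temkin \cite{ALT}, which refines \cite{AK}. Let $P \to B$ be a surjection of projective varieties with geometrically integral generic fibre, and let $Z \subsetneq P$ be closed. Then there are projective pairs $(T, \Delta)$ and $(\Sigma, E)$, a generically finite surjection $T \to B$, and a birational morphism from $\Sigma$ to the main component of $P \times_B T$, such that $E$ contains the preimages of $Z$ and $\Delta$ and the map $\Sigma \to T$ is \emph{semistable}. This means that, in suitable \'etale local coordinates, it is given by
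\[
t_i = \prod_{j \in J_i} x_j, \qquad i = 1, \dots, d.
\]
Here the sets $J_i$ are disjoint and not empty, and $J_i$ has one element for $i > r$. The divisor $E$ is the union of the preimage of $\Delta$ and of a horizontal part $E_h$, which is cut out by a product $z$ of coordinates that do not occur in any $J_i$.
\end{para}

\begin{lem}\label{sslattice}
In this situation, let $e \colon \Sigma \setminus E \to \Sigma \times T^\circ$ be the graph. Then $e_*\CO$ has a lattice on $\Sigma \times T$.
\end{lem}

\begin{proof}
Let $M$ be the direct image of $\CO_\Sigma(*E)$ by the graph $\Sigma \to \Sigma \times T$. Up to a shift it is a module, locally equal to $\bigoplus_\beta \CO_\Sigma(*E)\,\partial_t^\beta\delta$. Let $L \subset M$ be the $\CD_\Sigma \boxtimes \CO_T$-submodule generated by $\CO_\Sigma(E_h)\,\delta$. It is coherent, and it is locally generated by $v := z^{-1}\delta$. We have $t_iv = (\prod_{j \in J_i} x_j)\,v$ and, for $j \in J_i$,
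\[
\theta_i v = -\partial_{x_j} x_j v \quad (i \leq r), \qquad
\partial_{t_i} v = -\partial_{x_j} v \quad (i > r).
\]
So $L$ is stable under $\CD_T^{\log}$. Over $T^\circ$ it is therefore a $\CD$-submodule of $M$ containing a generator, whence $L|_{T^\circ} = M|_{T^\circ}$. Since $\theta_i$ commutes with $\CD_\Sigma$,
\[
\theta_i^{|J_i|} v = \pm \Bigl(\prod_{j \in J_i} \partial_{x_j} x_j\Bigr) v
= \pm\, t_i \Bigl(\prod_{j \in J_i} \partial_{x_j}\Bigr) v \in t_iL.
\]
Thus $\theta_i$ is nilpotent on $L/t_iL$. As $t_i$ is injective on $M$, this quotient agrees with the derived one, and $L$ is unipotent.
\end{proof}

\begin{prop}\label{exist}
Let $S$ be a smooth variety, $\overline{S}$ a projective compactification and $\sigma \colon S \to W$ a map. There are a projective pair $(T, \Delta)$ with $T^\circ$ affine and a generically finite surjection $f \colon T \to \overline{S}$ with $f(T^\circ) \subset S$, such that $K_{\sigma f}$ has a lattice on $W \times T$.
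\end{prop}

\begin{proof}
By \ref{lattice}(2) we may restrict $K_\sigma$ to a chart $X$. There it has the form $h_*\omega_I$, for a map of schemes $h \colon I \to X \times S$, where $\omega_I$ is the dualizing D-module. We prove the assertion for all objects of this form. Embedding $X$ as an open subscheme of a projective scheme, we may assume that $X$ is projective.

Call $M \in \D(X \times S)$ \emph{good} if $f^!M$ has a lattice for some $f$ as in the statement. By resolution of singularities, any two such maps $f$ are dominated by a third one, and $T^\circ$ may be taken affine and as small as we like. Since lattices are stable under inverse image, it is enough to check goodness after a generically finite dominant base change. For the same reason, and by \ref{lattice}(1), the cone of a map between good objects is good.

We argue by induction on the dimension $n$ of the generic fibre of $I \to S$, the case of an empty fibre being clear. A closed subscheme of $I$ and its complement give a distinguished triangle. After a base change, we may therefore assume that $I$ is an affine variety with geometrically integral generic fibre. Choose a projective compactification $P$ of $I$ that maps to $X \times \overline{S}$, and apply \ref{ssred} to $P \to \overline{S}$ with $Z = P \setminus I$. The fibres of $\Sigma$ over $T^\circ$ are not contained in $E$, so $T^\circ$ maps to $S$.

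Let $h' \colon \Sigma \setminus E \to X \times T^\circ$ be the induced map. Direct image by the proper map $\Sigma \to X$ preserves compact objects, so it takes the lattice of Lemma \ref{sslattice} to a lattice of $h'_*\omega$. Now $\Sigma \setminus E$ and $I \times_S T^\circ$ have a common open subscheme, over $X \times T^\circ$, whose two complements have generic fibres of dimension less than $n$. By induction, $h_*\omega_I$ is good.
\end{proof}

\begin{cor}\label{generic}
With the same notation, let $X \to W$ be a chart. There is a dense open subset $\spec R \subset S$ such that the image of $K_\sigma$ in $\D(X)_R$ is compact.
\end{cor}

\begin{proof}
Choose $\spec R$ such that $T^\circ$ is finite and \'etale over it. Over this open subset, $K_\sigma$ is a direct summand of $f_*K_{\sigma f}$.
\end{proof}

\begin{prop}\label{compact}
Let $(T, \Delta)$ be a projective pair, $\sigma \colon T^\circ \to W$ a map and $L$ a lattice of $K_\sigma$ on $W \times T$. The objects
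\[
F_m := \Gamma(T, L(m\Delta)), \qquad m \geq 0,
\]
are compact in $\D(W)$, and $\colim_m \langle F_m, N \rangle \cong \Gamma(T^\circ, \sigma^!N)$ for $N \in \D(W)$.
\end{prop}

\begin{proof}
The formula follows from \eqref{pairing}, because $\colim_m F_m = \Gamma(T^\circ, K_\sigma)$. Put $F := F_m$. It is coherent, since $T$ is projective. Let $\CP$ be the class of the bounded below objects $B \in \D(W)$ for which
\[
\langle B, \DD F \rangle \lto \dR(W, B \otimes \DD F) = \Hom(F, B)
\]
is an isomorphism. It is enough to prove that $F \in \CP$. Indeed, write $\DD F$ as a filtered colimit of compact objects $N_\alpha$. If $F \in \CP$, then
\[
\Hom(\DD F, \DD F) \cong \langle F, \DD F\rangle \cong \colim_\alpha \langle F, N_\alpha \rangle \cong \colim_\alpha \Hom(\DD F, N_\alpha).
\]
So $\DD F$ is a retract of some $N_\alpha$, and $F$ is compact.

The class $\CP$ is triangulated and contains the bounded below safe objects. It also has the following property.
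\begin{enumerate}
\item[$(*)$] Let $B$ be a $k[s_1, \dots, s_n]$-module in $\D(W)$ on which the $s_i$ are locally nilpotent. If $B \otimes_{k[s]} k \in \CP$, then $B \in \CP$.
\end{enumerate}
To see this, note that $B[n]$ is the colimit over $a$ of $B \otimes_{k[s]} k[s]/(s_1^a, \dots, s_n^a)$. These terms are iterated extensions of $B \otimes_{k[s]} k$. So they lie in $\CP$ and are uniformly bounded below, and both functors commute with their colimit.

By Mayer--Vietoris, $F$ is a finite iterated extension of shifts of objects $\Gamma(T_0, L)$, where $T_0 \subset T$ is affine with coordinates as in \ref{log}. Take the fibre of $B \to B[t_i^{-1}]$ successively for $i = 1, \dots, r$. This exhibits $\Gamma(T_0, L)$ as an iterated extension of objects $B_I$, for $I \subset \{1, \dots, r\}$, such that the $t_i$ with $i \in I$ are locally nilpotent on $B_I$ and $B_I/t_I = \Gamma(\Delta_I^\circ, L|_{\Delta_I^\circ})$. Apply $(*)$ first to the $t_i$ and then to the $\theta_i$, $i \in I$. By Lemma \ref{koszul} and \ref{lattice}(3), we are reduced to showing that
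\[
\Gamma\bigl(\Delta_I^\circ, (g_!K_\sigma)|_{W \times \Delta_I^\circ}\bigr) \in \CP.
\]
This object is bounded, and it is safe by Lemma \ref{safe} and \ref{facts}.
\end{proof}

\section{Compact generators}

We now extend the objects $F_m$ to the whole stack. Throughout this section we fix $U \subset V$ and we assume that $\Lim(\tau) \subset V$ for every arc $\tau$ in $U$.

\begin{prop}\label{clean}
Let $(T, \Delta)$ be a pair, $\sigma \colon T^\circ \to U$ a map and $W \supset V$. A lattice $L$ of $K_\sigma$ on $W \times T$ is extended from $V$.
\end{prop}

\begin{proof}
Let $X \to W$ be a chart and let $Z \subset X$ be the preimage of $W \setminus V$. We must show that the restriction $L_Z \in \D(Z) \otimes \Log(T)$ is zero.

Take closed points $y \in Z$ and $t \in T$. Choose a smooth pointed curve and a map of pairs $c \colon (C, 0) \to (T, \Delta)$ with $c(0) = t$. Then $\tau := \sigma c$ is an arc in $U$ and $c^*L$ is a lattice of $K_\tau$. By hypothesis, the fibre of $\ind(c^*L) \cong g_!K_\tau$ at $(y,0)$ vanishes. By Lemma \ref{koszul}, so does the fibre of $c^*L$ at $(y,0)$, which is the fibre of $L$ at $(y,t)$. By the same lemma, the fibre of $\ind L$ at $(y,t)$ vanishes.

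Thus $\ind L_Z$ has zero fibre at every closed point of $Z \times T$. It is holonomic, being a restriction of $g_!K_\sigma$, so it is zero. By Lemma \ref{koszul} once more, $L_Z = 0$.
\end{proof}

\begin{prop}\label{generators}
There is a set of compact objects $G \in \D(Y)$ with the following properties.
\begin{enumerate}
\item For every $N \in \D(Y)$ we have $\Hom(G, N) \cong \Hom(G|_V, N|_V)$.
\item If $\Hom(G, N) = 0$ for all these $G$, then $N|_U = 0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the data consisting of a projective pair $(T, \Delta)$ with $T^\circ$ affine, a map $\sigma \colon T^\circ \to U$ and a lattice $L$ of $K_\sigma$ on $V \times T$. Let $F_m \in \D(V)$ be the compact objects of Proposition \ref{compact}. We claim that $j_*F_m$ is coherent for every inclusion $j \colon V \to W$.

By Proposition \ref{exist}, there are a generically finite surjection of projective pairs $f \colon T' \to T$ and a lattice $L'$ of $K_{\sigma f}$ on $W \times T'$. By uniqueness, $L'$ restricts to $f^*L$ over $V$. Proposition \ref{clean} then gives $L' \cong j_*f^*L \cong f^*j_*L$. Since $T$ and $T'$ are smooth and the characteristic is zero, the trace splits the map $\CO_T \to f_*\CO_{T'}$ in $\QCoh(T)$. Hence $j_*F_m$ is a direct summand of
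\[
\Gamma\bigl(T', L' \otimes f^*\CO_T(m\Delta)\bigr),
\]
which is coherent. This proves the claim.

So the direct image of $F_m$ on $Y$ is coherent on every quasi-compact open substack. Let $G_m$ be its Verdier dual. By \ref{facts}(2) and the projection formula,
\[
\Hom(G_m, N) \cong \lim_W \dR(W, j_*F_m \otimes N|_W) \cong \dR(V, F_m \otimes N|_V) \cong \langle F_m, N|_V \rangle.
\]
Thus $G_m$ is compact and satisfies (1). We take all the objects $G_m$, for all the data.

If $N$ is right orthogonal to them, Proposition \ref{compact} shows that $\sigma^!N = 0$ for each datum. Let $X \to U$ be a chart and $S \subset X$ a smooth locally closed subvariety. Proposition \ref{exist} provides a datum in which $\sigma$ factors through a dominant map $T^\circ \to S$. This map is faithfully flat over a dense open subset of $S$, so $N$ restricts to zero on that subset. By noetherian induction, $X$ has a finite stratification such that $N$ restricts to zero on each stratum. Therefore $N|_U = 0$.
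\end{proof}

\begin{thm}\label{sufficient}
If $Y$ has bounded limits, then $\D(Y)$ is compactly generated.
\end{thm}

\begin{proof}
Apply Proposition \ref{generators} to every $U$.
\end{proof}

\section{Dualizability and products}

Restriction to an open substack need not commute with infinite products. In this section we show that limit points produce this phenomenon, and that in a dualizable category it cannot occur at arbitrarily distant points.

\begin{defn}
Let $U \subset V$. We say that $V$ \emph{shields} $U$ if, for every $y \in Y(k)$ outside $V$, every product of copies of $y_*k$ in $\D(Y)$ restricts to zero on $U$.
\end{defn}

If $y \in W$, such a product is extended from $W$, and its restriction to $W$ is the corresponding product in $\D(W)$. This is because direct image from $W$ is a fully faithful right adjoint.

\begin{prop}\label{shield}
If $V$ shields $U$, then $\Lim(\sigma) \subset V$ for every arc $\sigma$ in $U$.
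\end{prop}

\begin{proof}
Let $\sigma \colon C \setminus \{0\} \to U$ be an arc, let $y \notin V$, and choose $W \supset V$ containing $y$. By Proposition \ref{exist}, there are a smooth projective curve $T$, finite over the smooth completion of $C$ by a map $f$, and a lattice $L$ of $K_{\sigma f}$ on $W \times T$. The object $H := y^!L \in \Log(T)$ is unipotent, and it vanishes on $T^\circ$ because $y \notin U$. Let us prove that $H = 0$.

Let $N := \prod_I y_*k \in \D(W)$ for a set $I$. With the notation of Proposition \ref{compact},
\[
\langle F_m, N \rangle \cong \Hom(\DD F_m, N) \cong \prod_I y^!F_m \cong \prod_I \Gamma(T, H(m\Delta)).
\]
The colimit over $m$ is $\Gamma(T^\circ, (\sigma f)^!N)$, which is zero by hypothesis. Fix a point of $\Delta$ with local parameter $t$, and let $M$ be the stalk at this point of a cohomology sheaf of $H$. We have just seen that every element of $\prod_I M$ is killed by a power of $t$. Taking $I = M$, we find that $M$ is killed by a single power of $t$.

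Put $\theta := t\partial_t$ and $M[t] := \ker(t \colon M \to M)$. Both $M/tM$ and $M[t]$ are subquotients of the cohomology of $H/t$, where the residue induces $\theta$ on the first one and $\theta + 1$ on the second one. So $\theta$ is locally nilpotent on $M/tM$, and $\theta + 1$ is locally nilpotent on $M[t]$. Suppose that $M \neq 0$, and let $a \geq 0$ be maximal with $t^aM \neq 0$. Multiplication by $t^a$ maps $M/tM$ onto $t^aM$, so $\theta - a$ is locally nilpotent on $t^aM$. But $t^aM \subset M[t]$ and $a \neq -1$, a contradiction. Hence $H = 0$.

It follows that $y^!g_!K_{\sigma f} \cong \ind H = 0$. Shrink $C$ so that $T^\circ$ is finite and \'etale over $C \setminus \{0\}$. Then $K_\sigma$ is a direct summand of $f_*K_{\sigma f}$. Since $f$ is finite, $f_*$ commutes with $g_!$, so $y^!g_!K_\sigma = 0$. Therefore $y \notin \Lim(\sigma)$.
\end{proof}

The next lemma is a variant of the description of compact objects in \cite[\S 2.3]{DG2}.

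\begin{lem}\label{bounded}
Let $R$ be a commutative $k$-algebra and $\varphi \colon M \to M'$ a compact morphism in $\D(Y)_R$. There is a $V$ such that $u\varphi = 0$ for every map $u \colon M' \to E$, whenever $E|_V = 0$ and $E$ is extended from some quasi-compact open substack.
\end{lem}

\begin{proof}
Otherwise we construct inductively $V_1 \subset V_2 \subset \cdots$ and maps $u_n \colon M' \to E_n$, such that $u_n\varphi \neq 0$, $E_n|_{V_n} = 0$ and $E_n$ is extended from $V_{n+1}$. Every $W$ is noetherian, so $W \cap \bigcup_n V_n \subset V_m$ for some $m$, and then $E_n|_W = 0$ for $n \geq m$. As $\D(Y)_R = \lim_W \D(W)_R$, it follows that $\bigoplus_n E_n$ is also the product of the $E_n$. The $u_n$ therefore define a map $M' \to \bigoplus_n E_n$. Its composite with $\varphi$ factors through a finite sum, a contradiction.
\end{proof}

\begin{lem}\label{spread}
Let $\C$ be a dualizable category, $R$ a finitely generated domain over $k$ with fraction field $\Omega$, and $Q \in \C_\Omega$ a compact object. After inverting a nonzero element of $R$, there is a compact object $Q' \in \C_R$ such that $Q' \otimes_R \Omega \cong Q \oplus Q[1]$.
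\end{lem}

\begin{proof}
Use the presentation \ref{dual}(1). The object $Q$ is compact in $\mathsf{K}_\Omega$. By the Thomason--Neeman localization theorem \cite[Theorem 2.1]{Ne}, there is a compact object $Q' \in \mathsf{K}_R$ with $Q' \otimes_R \Omega \cong Q \oplus Q[1]$. The compact object $q(Q')$ vanishes over $\Omega$, so its identity is killed by a nonzero element of $R$. Once this element is inverted, $Q'$ lies in $\C_R$.
\end{proof}

\begin{prop}\label{necessary}
If $\D(Y)$ is dualizable, then every $U$ is shielded by some $V$.
\end{prop}

\begin{proof}
Suppose that it is not so. We find $U = W_1 \subset W_2 \subset \cdots$, points $y_n \in W_{n+1} \setminus W_n$ and products $N_n$ of copies of $y_{n*}k$, such that $N_n|_U \neq 0$ for all $n$. A quasi-compact open substack contains only finitely many of the $y_n$. We will prove the following assertion.
\begin{enumerate}
\item[$(**)$] For every smooth affine variety $S = \spec R$ and every $\sigma \colon S \to U$, there is a dense open subset of $S$ on which $\sigma^!N_n = 0$ for all $n \gg 0$.
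\end{enumerate}
By noetherian induction on a chart of $U$, this gives $N_n|_U = 0$ for $n \gg 0$, a contradiction.

Let $\Omega$ be the fraction field of $R$. The category $\D(Y)_\Omega$ is the category of D-modules on the $\Omega$-stack $Y_\Omega$, and $\sigma$ defines a rational point $x$ of $Y_\Omega$. The holonomic object $Q := x_!\Omega$ corepresents the continuous functor $x^!$. So it is compact, and
\begin{equation}\label{genfibre}
\Hom(Q, N \otimes_k \Omega) \cong \Gamma(S, \sigma^!N) \otimes_R \Omega, \qquad N \in \D(Y).
\end{equation}
After shrinking $S$, choose a compact object $Q' \in \D(Y)_R$ as in Lemma \ref{spread}.

\emph{Step 1. We have $\Hom(Q', N_n \otimes_k R) = 0$ for $n \gg 0$.}
Shifting each $N_n$, we may assume that this complex has nonzero $H^0$ whenever it is not zero. Since $Q'$ is compact, it is then enough to prove that
\[
N_\infty := \colim_m \prod_{n \geq m} (N_n \otimes_k R)
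\]
is zero. This can be checked in $\D(Y)$. By \ref{dual}(2), it suffices to show that every composite
\[
M_0 \xrightarrow{\varphi_0} M_1 \xrightarrow{\varphi_1} M_2 \xrightarrow{\varphi_2} M_3 \xrightarrow{u} N_\infty,
\]
with $\varphi_0$, $\varphi_1$, $\varphi_2$ compact, is zero. Indeed, for a sequence of compact morphisms the towers $H^s\Hom(M_i, N_\infty)$ will then be pro-zero.

The map $u\varphi_2$ lifts to a family of maps $u_n \colon M_2 \to N_n \otimes_k R$, for $n \geq m$. Each $u_n\varphi_1$ factors through a finite sum of copies of $N_n$, that is, through a product of shifts of $y_{n*}k$. Take $V$ as in Lemma \ref{bounded} for $\varphi_0$. For $n \gg 0$ we have $y_n \notin V$, so $\varphi_0$ kills every map from $M_1$ to a shift of $y_{n*}k$, and hence every map to a product of such objects. Thus $u_n\varphi_1\varphi_0 = 0$ for $n \gg 0$, and the composite is zero.

\emph{Step 2. Comparison with $\sigma^!$.}
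Now take $V \supset U$ as in Lemma \ref{bounded} for the identity of $Q'$, and let $j$ be its inclusion. The lemma applies to the fibre of $N_n \otimes_k R \to j_*j^*(N_n \otimes_k R)$ and to its shifts. Hence $\Hom(Q', N_n \otimes_k R) \cong \lambda(N_n|_V)$, where
\[
\lambda \colon \D(V) \lto \Mod_R, \qquad \lambda(N) := \Hom(Q'|_V, N \otimes_k R).
\]
The object $Q'|_V$ is compact because $j_*$ is continuous. By \ref{facts}(4), continuous functors $\D(V) \to \Mod_R$ correspond to objects of $\D(V)_R$. The object $\Lambda$ that corresponds to $\lambda$ is compact. To see this it suffices to replace $Q'|_V$ by a generator $F \otimes_k R$ with $F$ compact, for which we get $\DD F \otimes_k R$. By \eqref{pairing}, the functor $\Gamma(S, \sigma^!-)$ corresponds to $K := \Gamma(S, K_\sigma)$.

Applying \eqref{genfibre} to the objects extended from $V$, we obtain
\[
\Lambda \otimes_R \Omega \cong (K \oplus K[-1]) \otimes_R \Omega.
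\]
As $\Lambda$ is compact, after shrinking $S$ this isomorphism comes from a map $\Lambda \to K \oplus K[-1]$. By Corollary \ref{generic}, we may assume that the cone of this map is compact on a chart of $V$. The cone vanishes over $\Omega$, so it vanishes after shrinking $S$ once more. Then $\Gamma(S, \sigma^!N_n)$ is a direct summand of $\lambda(N_n|_V)$, and $(**)$ follows from Step 1.
\end{proof}

\begin{thm}\label{converse}
If $\D(Y)$ is dualizable, then $Y$ has bounded limits.
\end{thm}

\begin{proof}
This follows from Propositions \ref{necessary} and \ref{shield}.
\end{proof}

\begin{cor}\label{main}
Let $Y$ be an algebraic stack, locally of finite type over an algebraically closed field of characteristic zero, with schematic quasi-compact diagonal and affine stabilizers. The following are equivalent.
\begin{enumerate}
\item The category $\D(Y)$ is compactly generated.
\item The category $\D(Y)$ is dualizable.
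\item The stack $Y$ has bounded limits.
\end{enumerate}
\end{cor}

\begin{proof}
The implication from (1) to (2) is general. The other two are Theorems \ref{converse} and \ref{sufficient}.
\end{proof}

\section{Truncatability and Deligne--Mumford stacks}

We finish by comparing our condition with that of Drinfeld and Gaitsgory and by making it explicit when the stabilizers are finite. Recall that $U$ is co-truncative when the restriction $j^* \colon \D(Y) \to \D(U)$ has a left adjoint.

\begin{cor}\label{cotrunc}
A quasi-compact open substack $U \subset Y$ is co-truncative if and only if $\Lim(\sigma) \subset U$ for every arc $\sigma$ in $U$.
\end{cor}

\begin{proof}
If $j^*$ has a left adjoint, it preserves products. So $U$ shields itself, and Proposition \ref{shield} applies. Conversely, apply Proposition \ref{generators} with $V = U$. The objects $G|_U$ generate $\D(U)$, and the left adjoint of $j^*$ is defined on them, with value $G$. The objects on which it is defined are closed under shifts and colimits, so it is defined everywhere.
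\end{proof}

\begin{cor}
If $\D(Y)$ is compactly generated, so is $\D(Z)$ for every locally closed substack $Z \subset Y$. Conversely, $\D(Y)$ is compactly generated if this holds for each irreducible component of $Y$.
\end{cor}

\begin{proof}
The functor $g_!$ commutes with restriction to open substacks and with direct image from closed ones. So the limit set in $Z$ of an arc in $Z$ is the intersection of $Z$ with its limit set in $Y$, and both sets agree if $Z$ is closed. For the converse, note that $U$ meets finitely many irreducible components and that every arc in $U$ lies in one of them. Now use Corollary \ref{main}.
\end{proof}

\begin{cor}\label{dm}
Suppose that $Y$ is a Deligne--Mumford stack, for instance any scheme locally of finite type over $k$. Then $\D(Y)$ is compactly generated, or equivalently dualizable, if and only if every irreducible component of $Y$ is quasi-compact.
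\end{cor}

\begin{proof}
Let $\sigma$ be an arc in $U$, and let $(X, x) \to (Y, y)$ be \'etale with $X$ affine. After shrinking $C$, the scheme $I := X \times_Y (C \setminus \{0\})$ is finite and \'etale over $C \setminus \{0\}$. Let $\overline{I}$ be the normalization of $X \times C$ in $I$. It is a disjoint union of smooth curves, finite over $X \times C$. The restriction of $g_!K_\sigma$ to $X \times C$ is the direct image of the $!$-extension of $\CO_I$ to $\overline{I}$. This extension has a nonzero fibre at each point of $\overline{I} \setminus I$. So $y \in \Lim(\sigma)$ if and only if $\overline{I}$ has a point above $(x,0)$.

In that case $y$ lies in the closure of $U$. Conversely, if $y$ lies in the closure of $U$, there is a smooth curve mapping to $X$ that passes through $x$ and has its generic point over $U$. It gives an arc with $y$ in its limit set. Thus $Y$ has bounded limits if and only if the closure of every $U$ is quasi-compact. This closure is the union of the finitely many irreducible components that meet $U$.
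\end{proof}

\begin{ex}
An infinite chain of projective lines has a compactly generated category of D-modules, by Corollary \ref{dm}. It is not truncatable: by Corollary \ref{cotrunc} and the proof above, a co-truncative open subscheme is also closed. So truncatability is not a necessary condition.

The affine plane with infinitely many origins has a category of D-modules that is not even dualizable. For stacks the answer depends on the stabilizers. Over $\mathbb{C}$, glue infinitely many copies of $[\mathbf{A}^2/\mathbf{G}_m]$ along the complement of the origin. By the example of Section 2 and Corollary \ref{main}, the resulting smooth irreducible stack has a compactly generated category of D-modules for the weights $(1,1)$, and a non-dualizable one for the weights $(1,-1)$.
\end{ex}

\end{document}
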